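\documentclass[11pt,oneside,leqno]{amsart}
\usepackage{amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corl}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\E{\mathbb{E}}
\newcommand\Prob{\mathbb{P}}
\newcommand\calA{\mathcal{A}}
\newcommand\calE{\mathcal{E}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fg{\mathfrak{g}}
\newcommand\fh{\mathfrak{h}}
\newcommand\fn{\mathfrak{n}}
\newcommand\fs{\mathfrak{s}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
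\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}

\title[Non-tempered multiplicities of lattices]{On the non-tempered multiplicities\\ of a higher rank lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a semisimple Lie group whose simple factors have real rank at least two. If $G$ is not simple, we prove that its irreducible uniform lattices satisfy Sarnak's density hypothesis, with a constant that does not depend on the lattice. The lattices need not be congruence subgroups, and need not be commensurable. For simple classical groups, and representations that decay slowly along the first fundamental coweight, we prove such a bound with a loss in the exponent that tends to zero as the group grows. In geometric terms, we obtain power saving volume bounds for Betti numbers of compact locally symmetric orbifolds.
\end{abstract}

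\maketitle

\section{Introduction}

Many invariants of a lattice in a semisimple Lie group $G$ are at most linear in its covolume, and in higher rank they tend to be much smaller. Samet \cite{Sa} proved both statements for the number of conjugacy classes of maximal finite subgroups. His sublinear bound applies to arbitrary irreducible lattices in a higher rank group with property (T). It comes from the Benjamini--Schramm convergence theorem of \cite{7S}, whose main purpose was to prove sublinear bounds for Betti numbers, and for the multiplicity $\mult(\pi,\Gamma)$ of a non-tempered representation $\pi$ in $L^2(\Gamma\backslash G)$. That theorem is proved by compactness, and leaves the true rate of growth open.

For multiplicities there is a precise prediction. Let $p(\pi)$ be the infimum of all $p\ge2$ for which the $K$-finite matrix coefficients of $\pi$ lie in $L^p(G)$. Sarnak and Xue \cite{SX} conjectured that
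\[
\mult(\pi,\Gamma)\ll_\eps\vol(\Gamma\backslash G)^{2/p(\pi)+\eps}
\]
as $\Gamma$ runs over the principal congruence subgroups of a fixed arithmetic lattice. Sarnak's density hypothesis asks for the same bound after summing over a bounded set of representations (see \cite{GK}). Here we call a set of irreducible unitary representations \emph{bounded} if their infinitesimal characters are bounded. We prove that, in a product of higher rank groups, the hypothesis holds for all irreducible uniform lattices at once.

\begin{thm}\label{thm:product}
Let $G$ be a connected linear semisimple Lie group with at least two simple factors, all of real rank at least two. Let $\calA$ be a bounded set of representations, let $p>2$ and $\eps>0$. Then every irreducible uniform lattice $\Gamma<G$ satisfies
\[
\sum_{\pi\in\calA,\ p(\pi)\ge p}\mult(\pi,\Gamma)\le c\cdot\vol(\Gamma\backslash G)^{2/p+\eps},
\]
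where $c=c(G,\calA,\eps)$.
\end{thm}

This is a special case of a theorem that also covers simple groups. Let $\fa$ be a maximal split abelian subalgebra, and put
\[
\ell(\eta)=\sum_\beta\dim\fg_\beta\cdot\max(\beta(\eta),0)\qquad(\eta\in\fa),
\]
where $\beta$ runs over all restricted roots. On the positive chamber, $\ell=2\rho$. The basis of $\fa$ dual to the simple roots consists of the \emph{fundamental coweights}. For such a coweight $\omega$, let $\theta_\omega(\pi)$ be the supremum of all $\theta$ such that the $K$-finite matrix coefficients of $\pi$ at $\exp(t\omega)$ are $O(e^{-\theta\ell(t\omega)})$ as $t\to+\infty$. If $p(\pi)>2$, then $\theta_\omega(\pi)\le1/p(\pi)$ for some $\omega$.

Suppose that $H$ is a simple factor of the centralizer of $\omega$, of real rank at least two. Let $\eta_1,\dots,\eta_r\in\fa$ be its fundamental coweights, and let $\ell_H$ be its own function $\ell$. Put
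\begin{equation}\label{eq:kappa}
\kappa(\omega)=\max_H\ \min_i\ \max_{\eta\in\fa,\ [\eta,\fh]=0}\ \frac{\ell_H(\eta_i)}{\ell(\eta_i+\eta)}\ \in[0,1],
\end{equation}
and $\kappa(\omega)=0$ if there is no such $H$.

\begin{thm}\label{thm:general}
Let $G$ be a connected linear semisimple Lie group, possibly simple, whose simple factors have real rank at least two. Let $\omega$ be a fundamental coweight, $\calA$ a bounded set of representations, $0\le\theta\le\frac12$ and $\eps>0$. Then every irreducible uniform lattice $\Gamma<G$ satisfies
\[
\sum_{\pi\in\calA,\ \theta_\omega(\pi)\le\theta}\mult(\pi,\Gamma)\le c\cdot\vol(\Gamma\backslash G)^{2\theta+(1-\kappa(\omega))(1-\theta)+\eps},
\]
where $c=c(G,\calA,\eps)$.
\end{thm}

The exponent of Sarnak and Xue is $2\theta$. If $G$ is not simple, we may take for $H$ a factor of $G$, and then $\kappa(\omega)=1$. For the first fundamental coweight of a classical group, the loss $1-\kappa(\omega_1)$ is at most
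\begin{equation}\label{eq:table}
\begin{array}{llll}
2/(n+1)&\text{for }\SL_n(\R),\ \SL_n(\C),\ n\ge4,\quad&2/(n+2)&\text{for }\Sp_{2n}(\R),\ n\ge3,\\[2pt]
2/(q+1)&\text{for }\SU(p,q),\ 3\le p\le q,&2/q&\text{for }\SO(p,q)^\circ,\ 3\le p<q.
\end{array}
\end{equation}

Here is a geometric consequence. Write $X=G/K$ and $\delta(G)=\rk_\C G-\rk_\C K$.

\begin{corl}\label{corl:betti}
Let $i$ be a degree with $|2i-\dim X|>\delta(G)$, and let $\Gamma<G$ be any irreducible uniform lattice.
\begin{enumerate}
\item If $G$ is as in Theorem \ref{thm:product}, then $b_i(\Gamma\backslash X)\le c\cdot\vol(\Gamma\backslash X)^{1-\alpha}$, where $c,\alpha>0$ depend only on $G$.
\item If $G=\SL_n(\C)$ and $n\ge4$, then $b_i(\Gamma\backslash X)\le c(n,\eps)\cdot\vol(\Gamma\backslash X)^{1-\frac1{n^2-1}+\eps}$.
\end{enumerate}
\end{corl}

\medskip
The earlier bounds with a power saving that we know of use congruence conditions. For congruence subgroups of a fixed lattice, some power is saved by \cite{7S} and \cite{FL}; see \cite{GK}. The conjectured exponent was obtained in \cite{SX} for $\SL_2(\R)$ and $\SL_2(\C)$. Spherical density theorems for $\SL_n(\mathbb Z)$ and some inner forms are due to Blomer \cite{Bl}, Assing--Blomer \cite{AB} and Assing--Blomer--Nelson \cite{ABN}. Cohomological representations of some classical groups are treated in \cite{MS,DG,EGG} by the endoscopic classification. See \cite{GK,Lu} for geometric approaches.

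The closest precedent of Theorem \ref{thm:product} is the work of Fr\k{a}czyk, Harcos, Maga and Mili\'cevi\'c \cite{FHMM}, which allows non-commensurable lattices. It treats certain congruence lattices in products of copies of $\SL_2$, with trace fields of bounded degree. For arbitrary lattices in a simple group of higher rank, Gekhtman, Machado, Solan and Yifrach \cite{GMSY} recently gave a rate of Benjamini--Schramm convergence in terms of iterated logarithms of the volume.

\medskip
Let us describe the proof. Let $V$ be the covolume, and consider geodesic segments in $\Gamma\backslash X$ of direction $\omega$ and $\ell$-length $\log V$. For such a segment, let $n$ be the number of segments with nearly the same endpoints. The density hypothesis follows if the mean of $n$ is $V^{o(1)}$. We first show that $n=V^{o(1)}$ for \emph{most} segments. The main difficulty is that a very small set of segments could still dominate the mean.

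To rule this out we move such a set by the group $H$, which commutes with the flow along $\omega$. By the pigeonhole principle, a move by an element $b$ divides $n$ by at most about $e^{\ell(b)}$. On the other hand, we prove that for every small set there is a direction in which $H$ expands it almost as much as it expands a ball in $H$ itself (Theorem \ref{thm:expansion}). Thus a small set on which $n$ is very large produces a large set on which $n$ is still large, and this contradicts the first step.

Both the first step and the expansion theorem rest on a rigidity statement for random measures on a unipotent group (Proposition \ref{prop:rigidity}). Its conclusion is modelled on the projective factor theorem of Nevo and Zimmer \cite{NZ}. Its proof adapts the product structure and commutator arguments of Einsiedler and Katok \cite{EK}. Arithmeticity is used only to bound the number of very short elements of $\Gamma$.

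\medskip
For simple groups we do not reach the conjectured exponent. In particular, Theorem \ref{thm:general} says nothing about simple groups of rank two, or about representations of a simple group that are nearly tempered. We also obtain no rate for the number of finite subgroups.

\section{Generalities}\label{sec:general}

\subsection{}\label{sub:notation}
Let $G$ be as in Theorem \ref{thm:general}. Fix a maximal compact subgroup $K$, the group $A=\exp\fa$, and the centralizer $M$ of $A$ in $K$. Let $\alpha_i$ be the simple roots, $\omega_i$ the fundamental coweights, and $N,N^-$ the positive and negative unipotent groups. We write $\ell(\exp\eta)=\ell(\eta)$, and $A^+$ for the closed positive chamber.

For a non-empty set $I$ of indices, let $U_I\subset N$ and $U_I^-\subset N^-$ be generated by the root spaces on which $\sum_{i\in I}\omega_i$ is positive, respectively negative. Let $L_I$ be the centralizer of this sum, and $Q_I=L_IU_I^-$. We identify $U_I$ with the open cell of $G/Q_I$. If $I$ contains all indices, then $U_I=N$ and $Q_I=P:=MAN^-$. If $I=\{i\}$, we write $U_i,L_i,Q_i$.

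Let $B_s$ be the open ball about $e$ for a left-invariant Riemannian metric. We scale the metric so that the closure of $B_2$ lies in $NP$ and in an exponential chart. Let $|g|$ be the displacement of the base point of $G/K$. Fix a probability density $\psi(g)=c\,e^{-C|g|}$ on $G$.

Groups act on the right. Implied constants never depend on the lattice, or on the measure space acted upon.

\subsection{}\label{sub:decay}
Let $H$ be a connected linear simple group of real rank at least two. There is a function $\xi$ on $H$, vanishing at infinity, such that
\begin{equation}\label{eq:decay}
|\langle hv,v\rangle|\le\xi(h)\|v\|^2
\end{equation}
for every vector $v$ fixed by the maximal compact subgroup, in every unitary representation without invariant vectors \cite{Oh}.

Let $\Gamma<G$ be an irreducible uniform lattice of covolume $V$. Let $m$ be the invariant probability measure on $Y=\Gamma\backslash G$, and let $\Gamma_x$ be the stabilizer of $x\in Y$. By Moore's theorem, every closed non-compact subgroup of $G$ is ergodic on $Y$.

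\begin{lemma}\label{lem:short}
For every $x\in Y$ we have $|\Gamma_x\cap B_2|\ll(\log(2+V))^{C}$, where $C=C(G)$.
\end{lemma}

\begin{proof}
The lattice is arithmetic \cite{Ma}, and its field of definition has degree $d\ll\log(2+V)$ by \cite[\S3]{Be}. Let $\gamma\in\Gamma_x\cap B_s$ with $s\le1$. The eigenvalues of $\Ad\gamma$ are $1+O(s)$. They are roots of a monic integer polynomial of degree $O(d)$ whose other roots lie on the unit circle, so the logarithmic Mahler measure of this polynomial is $O(s)$.

Take $s=cd^{-2}$ with $c$ small. By Dobrowolski's bound \cite{Do}, all roots are roots of unity. Their orders are $O(d^2)$, so the eigenvalues of $\Ad\gamma$ equal $1$. Elements of a uniform lattice are semisimple, so $\gamma$ is central. The lemma follows by packing.
\end{proof}

\subsection{}
We shall use the mass transport identity of Palm theory in the following form.

\begin{define}
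A \emph{Palm system} on a unimodular Lie group $S$ consists of a probability space $(Z,\Prob)$, Radon measures $\sigma_z$ on $S$ with $e\in\supp\sigma_z$, and points $z\cdot s\in Z$ defined for $\sigma_z$-almost every $s$. We require that $\sigma_{z\cdot s}=s^{-1}\sigma_z$, and that the \emph{flip} $(z,s)\mapsto(z\cdot s,s^{-1})$ preserves $d\Prob(z)\,d\sigma_z(s)$.
\end{define}

For example, if $S$ preserves a measure on $Z$ and $\Prob$ has density $f$, positive and continuous along orbits, then $\sigma_z=f(zs)\,ds$ is a Palm system.

Given a neighborhood $O$ of $e$, call a set $\Omega$ \emph{$O$-small} if $\Omega^{-1}\Omega\subset O$.

\begin{lemma}\label{lem:cover}
Suppose that $\Omega^{-1}$ is covered by $k$ sets that are $O$-small. Then for every event $E\subset Z$,
\[
\E\ \frac{\sigma_z\{s\in\Omega:z\cdot s\in E\}}{\sigma_z(O)}\le k\,\Prob(E).
\]
In particular, $\E[\sigma_z(\Omega)/\sigma_z(O)]\le k$.
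\end{lemma}

\begin{proof}
After the flip, the left side is $\int_E\int_{\Omega^{-1}}\sigma_z(sO)^{-1}d\sigma_z(s)\,d\Prob(z)$. An $O$-small set that contains $s$ lies in $sO$. So each of the $k$ sets contributes at most $1$ to the inner integral.
\end{proof}

From now on, random measures are taken up to a positive scalar. We normalize them by $\sigma(\phi_0)=1$, for a fixed $0\le\phi_0\in C_c(S)$ with $\phi_0(e)>0$, and use the vague topology. A random measure $\sigma$ is \emph{balanced} if $e\in\supp\sigma$ almost surely, and the flip $(\sigma,s)\mapsto(s^{-1}\sigma,s^{-1})$ preserves the class of $d\Prob(\sigma)\,d\sigma(s)$. In that case a property holds almost surely for $\sigma$ if and only if, almost surely, it holds for $s^{-1}\sigma$ for $\sigma$-almost every $s$. Convergence in measure transfers in the same way.

\begin{lemma}\label{lem:limit}
For any sequence of Palm systems on $S$, the laws of $\sigma_z$ are tight, and every limit is balanced.
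\end{lemma}

\begin{proof}
Tightness and the condition $e\in\supp\sigma$ follow from the last statement of Lemma \ref{lem:cover}. Let $\Omega$ be a bounded symmetric open neighborhood of $e$, and let $0\le\phi\in C_c(S)$ equal $1$ on $\Omega$. The measure
\[
\frac{1_\Omega(s)\,d\Prob(\sigma)\,d\sigma(s)}{\sigma(\phi)+(s^{-1}\sigma)(\phi)}
\]
does not depend on the normalization, and has mass at most $1$. For a Palm system it is flip invariant. The flip is continuous wherever $(s^{-1}\sigma)(\phi_0)>0$, which is almost everywhere. Hence the invariance passes to the limit.
\end{proof}

The next lemma is a version of the product lemma of \cite{EK}.

\begin{lemma}\label{lem:product}
Let $S=S_1\rtimes S_0$, and let $\tau$ be an automorphism of $S$ that contracts $S_1$ and is the identity on $S_0$. Let $\sigma$ be balanced, with $\tau$-invariant law. Then almost surely $\sigma$ is a product measure in the coordinates $s=uv$, where $u\in S_1$ and $v\in S_0$.
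\end{lemma}

\begin{proof}
Fix $\phi,\phi'\in C_c(S_0)$ with $\phi'\ge0$ and $\phi'(e)>0$. For a bounded Borel neighborhood $O$ of $e$ in $S_1$, put
\[
R^O_k(\sigma)=\frac{\sigma(1_{\tau^kO}\otimes\phi)}{\sigma(1_{\tau^kO}\otimes\phi')}.
\]
Fix $\sigma$ for the moment, and write $\sigma=\int\delta_u\times\sigma^u\,d\lambda(u)$ with $\lambda$ finite. For bounded neighborhoods $O',O''$ of $e$ and a locally integrable function $F$ with values in a separable Banach space, we have
\begin{equation}\label{eq:lebesgue}
\frac1{\lambda(u\,\tau^kO'')}\int_{u\,\tau^kO'}\|F(u')-F(u)\|\,d\lambda(u')\longrightarrow0
\end{equation}
in $\lambda$-measure. Indeed, the averaging operators here are uniformly bounded on $L^1(\lambda)$, by the covering argument of Lemma \ref{lem:cover}. This gives the claim for continuous $F$ of compact support, and then in general.

Apply \eqref{eq:lebesgue} to $F(u')=\big(v\mapsto\sigma^{u'}(\phi(v^{-1}\cdot))\big)$, with $v$ in a compact set and $O''\subset vOv^{-1}\subset O'$. Do the same for $\phi'$. We find that
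\[
R_k^O\big((uv)^{-1}\sigma\big)\longrightarrow\frac{\sigma^u(\phi(v^{-1}\cdot))}{\sigma^u(\phi'(v^{-1}\cdot))}
\]
locally in $\sigma$-measure. The limit does not depend on $O$.

As $\sigma$ is balanced, $R_k^{O_1}(\sigma)-R_k^{O_2}(\sigma)\to0$ in probability, for any $O_1,O_2$. The law of this difference does not depend on $k$. Hence $R_0^{O_1}=R_0^{O_2}$ almost surely. Letting the data vary in countable families, we see that the measures $\sigma(O\times\cdot)$ are all proportional. This proves the lemma.
\end{proof}

\section{Horospherical measures}\label{sec:horo}

In this section and the next, $H$ is a connected linear simple group of real rank $r\ge2$, and the notation of \S\ref{sub:notation} refers to $H$. Let $N_{\rm top}$ be the root group of the highest root. It is central in $N$, and lies in every $U_I$.

\subsection{Limits}\label{sub:limits}
Consider a sequence of measure preserving actions of $H$ on standard probability spaces $Z$, with probability densities $f$ satisfying
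\begin{equation}\label{eq:harnack}
f(zh)\le e^{C|h|}f(z)\qquad(z\in Z,\ h\in H),
\end{equation}
and with numbers $T\to\infty$. The constant $C$ is fixed, and we omit the index of the sequence. Fix $I$, and write $U=U_I$ and $Q=Q_I$. For $t\in\R^I$ put $g_t=\exp\sum t_i\omega_i$. Choose $z$ with density $f$, and independently choose $t$ uniformly in $[0,T]^I$. The measures
\[
\sigma_{z,t}=f(zg_tug_t^{-1})\,du
\]
form a Palm system on $U$. They do so also for each fixed $t$.

Let $\Pi$ be the projection onto the $H$-invariant functions. We call the sequence \emph{thin} if, for every compact $\Omega\subset H$, the functions
\[
F_t(z)=\int_\Omega f(zhg_t^{-1})\,dh
\]
satisfy $\sup_{t\in[0,T]^I}\|\Pi\sqrt{F_t}\|_2\to0$. By the Cauchy--Schwarz inequality, this holds if $F_t$, up to a summand of small integral, is supported on a set of small measure in each ergodic component.

For a measure $\sigma$ on $U$, let $\Lambda(\sigma)$ be the Zariski closure of its support in $H/Q$.

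\begin{prop}\label{prop:limits}
Let $\sigma$ be a limit in law of $\sigma_{z,t}$ along a thin sequence.
\begin{enumerate}
\item[(a)] The measure $\sigma$ is balanced, and its law is invariant under conjugation by every $g_t$.
\item[(b)] The law of $\Lambda(\sigma)$ is invariant under $U^-$ and under $K\cap Q$.
\item[(c)] Almost surely, $\inf_{\zeta\in N_{\rm top}}\sigma(\zeta O)=0$ for every bounded $O\subset U$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) This follows from Lemma \ref{lem:limit} and the averaging over $t$.

(b) Conjugation by some $g_t$ is a contraction $\tau$ of $U$. Let $O$ be the exponential of a ball, so that $\tau O\subset O$. Consider the polynomials of degree at most $d$ that vanish on $\supp\sigma\cap\tau^kO$. The dimension of this space is monotone in $k\in\mathbb Z$, and its law does not depend on $k$. So it is constant. Thus $\Lambda(\sigma)$ is almost surely the Zariski closure of the germ of $\supp\sigma$ at $e$.

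Let $q\in U^-$ and $z'=zg_tqg_t^{-1}$. Since $g_tqg_t^{-1}\to e$ in probability, \eqref{eq:harnack} shows that $\sigma_{z',t}$ has the same limit law as $\sigma_{z,t}$. For $u$ near $e$, write $qu=u'q'$ with $u'\in U$ and $q'\in Q$. The element $g_tq'g_t^{-1}$ stays bounded, so
\[
f(z'g_tug_t^{-1})\asymp f(zg_tu'g_t^{-1}).
\]
Hence $\sigma_{z',t}\asymp q^{-1}\sigma_{z,t}$ near $e$, for the action of $q$ on $H/Q$. The ratio of the two normalizing constants and its inverse are tight, by Lemma \ref{lem:cover}. So a joint limit $(\sigma,\sigma')$ satisfies $\Lambda(\sigma')=q^{-1}\Lambda(\sigma)$. For $q\in K\cap Q$, the point $zq$ has the law of $z$, and $\sigma_{zq,t}$ is the conjugate of $\sigma_{z,t}$ by $q$.

(c) We may take $O$ to be an open neighborhood of $e$. Let $u_0$ be uniform in a compact symmetric neighborhood $O_0\subset U$ of $e$, and put $x=zg_tu_0$. Given $t$, the density of $x$ is
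\[
F^0_t(x)=\frac1{\vol O_0}\int_{O_0}f(xug_t^{-1})\,du\ll\sigma_{z,t}(O_0^2).
\]
Define $F_t$ using a large compact set $\Omega=K\Omega$. Then $F_t$ is $K$-invariant. By \eqref{eq:harnack}, we have $F_t^0\ll F_t$, and $\sigma_{z,t}(\zeta O)\ll F_t(x\zeta)$ uniformly in $\zeta\in N_{\rm top}$. So \eqref{eq:decay} gives
\[
\E\sqrt{\frac{\sigma_{z,t}(\zeta O)}{\sigma_{z,t}(O_0^2)}}\ll\sup_t\int\sqrt{F_t(x)F_t(x\zeta)}\,dx\ll\xi(\zeta)+o(1).
\]
Pass to the limit, and let $\zeta\to\infty$.
\end{proof}

\subsection{Rigidity}

\begin{prop}\label{prop:rigidity}
Let $\sigma$ be a balanced random measure on $N$ with $A$-invariant law. Assume that the law of $\Lambda(\sigma)\subset H/P$ is $N^-$-invariant, and that $\sigma$ satisfies Proposition \ref{prop:limits}(c). Then almost surely $\supp\sigma\subset Q_i$ for some $i$.
\end{prop}

\begin{proof}
\noindent{\bf Step 1.}
Embed $H/P$ equivariantly in a projective space. The part of degree $d$ of the ideal of $\Lambda(\sigma)$ is a random point in a union of Grassmannians, with $AN^-$-invariant law. For a unipotent or an $\R$-diagonalizable one-parameter group, every recurrent point of a Grassmannian is fixed. So $\Lambda(\sigma)$ is almost surely $AN^-$-invariant, by Poincar\'e recurrence. Since $\sigma$ is balanced, the Lie algebra $\fs$ of the stabilizer of $\Lambda(\sigma)$ contains $\Ad(n)(\fa+\fn^-)$ for $n=e$ and for $\sigma$-almost every $n$.

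If $\fs$ meets a positive root space $\fh_\beta$ non-trivially, then it contains an $\mathfrak{sl}_2$-triple for $\beta$. It contains $\fh_{-\beta}$, so it contains all of $\fh_\beta$. Therefore $\fs+\mathrm{Lie}(M)$ is a subalgebra containing $\mathrm{Lie}(P)$. It follows that either $\fs=\fh$, or $\fs\subset\mathrm{Lie}(Q_i)$ for some $i$. In the second case, $N^-$ fixes $n^{-1}Q_i$ for $\sigma$-almost every $n$. It has a single fixed point in $H/Q_i$, so $\supp\sigma\subset Q_i$. It remains to exclude the first case, in which $\supp\sigma$ is Zariski dense in $N$.

\smallskip\noindent{\bf Step 2.}
Let $N_i=\exp(\fh_{\alpha_i}+\fh_{2\alpha_i})$, and let $\chi_i:N\to N_i$ be the retraction that kills the other root groups. The element $\exp(-\sum_{j\ne i}\omega_j)$ centralizes $N_i$ and contracts $\ker\chi_i$. By Lemma \ref{lem:product}, $\sigma$ is the product of a measure on $\ker\chi_i$ and a measure $\sigma_i$ on $N_i$. The support of $\sigma_i$ is Zariski dense in $N_i$.

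Let $\chi=(\chi_i):N\to\prod N_i$ and $N'=\ker\chi$. As $r\ge2$, we have $N_{\rm top}\subset N'$. For each $i$, the class of $\chi_*\sigma$ is the product of the class of $\sigma_i$ and a class on the other coordinates. Hence it is the class of $\prod\sigma_i$, and we can write
\[
\sigma=\int\sigma^s\,d\big(\textstyle\prod\sigma_i\big)(s),
\]
with $\sigma^s$ carried by $\chi^{-1}(s)$. The product structure says that
\begin{equation}\label{eq:move}
\sigma^{s'}=\sigma^s\cdot(s_i^{-1}s_i')
\end{equation}
for almost every pair $s,s'$ that differ only in the $i$-th coordinate.

\smallskip\noindent{\bf Step 3.}
For each $i$, take a sequence of independent samples from a probability measure equivalent to $\sigma_i$. Let $S_i\subset N_i$ be the set of samples, and let $s$ be the tuple of first samples. Almost surely each $S_i$ is Zariski dense, and \eqref{eq:move} holds throughout $\prod S_i$.

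Consider closed paths at $s$ that change one coordinate at a time. The \emph{holonomy} of such a path is the ordered product of the elements in \eqref{eq:move}; it lies in $N'$. The holonomies of the paths in $\prod S_i$ form a group $\Delta$, and $\sigma^s$ is right $\Delta$-invariant.

The groups $N_i$ generate $N$, so every element of $N'$ is the holonomy of a closed path in $\prod N_i$. Once the order of the coordinates to be changed is fixed, the holonomy is a polynomial in the intermediate values, and these values are free. Hence $\Delta$ is Zariski dense in $N'$. So $N'=\Omega\Delta$ for a compact set $\Omega$ \cite[Theorem 2.1]{Ra}.

We can therefore find compact sets $O\subset N$ and $\Omega\subset N'$, and a set of $s$ of positive measure, for which $\sigma^s(O)>0$ and $N'=\Omega\cdot\mathrm{Stab}(\sigma^s)$. For these $s$ and all $\zeta\in N_{\rm top}$,
\[
\sigma^s(\zeta O\Omega^{-1})=\sigma^s(O\Omega^{-1}\zeta)\ge\sigma^s(O).
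\]
Thus $\inf_\zeta\sigma(\zeta O\Omega^{-1})>0$. By assumption, this happens with probability zero.
\end{proof}

\subsection{Growth along a ray}\label{sub:growth}
Let $I=\{i\}$, and let $O\subset U_i$ be the exponential of a ball, for an inner product that makes the root spaces orthogonal. We take it so large that $B_2\subset OQ_i$. Put
\[
W_i(z,t)=\int_{g_tOg_t^{-1}}f(zu)\,du,\qquad
c_i(z,t)=\log\frac{W_i(z,t+1)}{W_i(z,t)}=\log\frac{\sigma_{z,t}(g_1Og_1^{-1})}{\sigma_{z,t}(O)}.
\]
Then $c_i\ge0$, and $c_i$ is small when $\sigma_{z,t}$ is close to $\delta_e$. By Lemma \ref{lem:cover}, the mean of $e^{c_i(z,t)}$ over $z$ is bounded uniformly in $t$. Since $W_i$ increases with $t$, and $W_i(z,1)\ll f(z)$, we have
\begin{equation}\label{eq:growth}
\log\frac{W_i(z,T')}{f(z)}\le\int_0^{T'}c_i(z,t)\,dt+O(1)\qquad(T'\ge0).
\end{equation}

\section{Expansion of small sets}\label{sec:expansion}

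The set $B_1gB_1$ is covered by $O(e^{\ell(g)})$ right translates of $B_1$. So the following rate of expansion is the best possible.

\begin{thm}\label{thm:expansion}
There is $s=s(H)$ such that for all $\eps,T_0>0$ there is $\delta>0$ with the following property. Let $H$ act ergodically on a standard probability space $(Z,m)$, preserving $m$, and let $E$ be a Borel set with $0<m(EB_1)<\delta$. Then there are an element $g=\exp(T\omega_i)$ with $T\ge T_0$, and a set $E'\subset EB_s$ with $m(E')\ge m(EB_1)/2r$, such that
\[
m(E''gB_1)\ge e^{(1-\eps)\ell(g)}\,m(E'')
\]
for every Borel set $E''\subset E'$.
\end{thm}

\begin{proof}
Suppose there is a sequence of counterexamples with $m(EB_1)\to0$. Put
\[
f(z)=\frac1{m(EB_1)}\int_H1_{EB_1}(zh)\,\psi(h)\,dh.
\]
This density satisfies \eqref{eq:harnack}. Its mass outside $EB_s$ tends to zero as $s\to\infty$, uniformly. Fix $s$ for which this mass is at most $1/4$. We have $f\le1/m(EB_1)$ everywhere, and $f\gg1/m(EB_1)$ on $EB_s$.

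For every compact $\Omega$ we have $m(E\Omega)\ll_\Omega m(EB_1)$. So the sequence is thin if $T\to\infty$ slowly enough. Take $t$ uniform in $[0,T]^r$. Let $\sigma_{z,t}$ be the measure of \S\ref{sub:limits} on $N$, and let $\sigma^i_{z,t_i}$ be the one on $U_i$. Pass to a joint limit $(\sigma,\sigma^1,\dots,\sigma^r)$.

Let $\varphi_i:N\to\fh_{\alpha_i}$ be the homomorphism given by the $\alpha_i$-component of the logarithm. It vanishes on $N\cap Q_i$. By Propositions \ref{prop:limits} and \ref{prop:rigidity}, almost surely $\supp\sigma\subset\ker\varphi_i$ for some $i$.

\smallskip\noindent{\bf Step 1.} \emph{Almost surely, if $\supp\sigma\subset\ker\varphi_i$, then $\supp\sigma^i\subset\ker\varphi_i$.}

Fix $\eps_1>0$, and a bounded open neighborhood $O\subset N$ of $e$ on which $\|\varphi_i\|<\eps_1$. Fix a bounded open neighborhood $O_1\subset U_i$ of $e$. For $u\in O_1$ we have
\[
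z':=z\exp(t_i\omega_i)\,u\exp(-t_i\omega_i)=zg_t\tilde ug_t^{-1},
\]
where $\tilde u$ lies in a fixed compact set $O_2$, and $\varphi_i(\tilde u)=\varphi_i(u)$. For $\eps_2>0$, let $\mathcal G$ be the event
\[
\sigma_{z,t}\{n\in O_2\overline O:\|\varphi_i(n)\|\ge\eps_1\}<\eps_2\,\sigma_{z,t}(O).
\]
If $\mathcal G$ holds and $\|\varphi_i(u)\|>2\eps_1$, then $\sigma_{z',t}=\tilde u^{-1}\sigma_{z,t}$ satisfies
\[
\sigma_{z',t}(O)<\eps_2\,\sigma_{z',t}(O_2^{-1}O).
\]
For fixed $t$, the set of points $z'$ with this property has probability $O(\eps_2)$, by Lemma \ref{lem:cover} on $N$. So Lemma \ref{lem:cover} on $U_i$ gives
\[
\E\bigg[1_{\mathcal G}\ \frac{\sigma^i_{z,t_i}\{u\in O_1:\|\varphi_i(u)\|>2\eps_1\}}{\sigma^i_{z,t_i}(\overline{O_1})}\bigg]\ll\eps_2.
\]
The integrand is lower semicontinuous, so the bound holds in the limit. Let $\eps_2\to0$, and then vary $\eps_1$ and $O_1$.

\smallskip\noindent{\bf Step 2.} \emph{Almost surely, if $\supp\sigma^i\subset\ker\varphi_i$, then $\sigma^i=\delta_e$.}

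Let $J=(K\cap Q_i)^\circ U_i^-$, and let $x\in U_i\subset H/Q_i$ be different from $e$. We claim that the rational function $q\mapsto\varphi_i(qx)$ does not vanish identically on $J$. Suppose that it does. We have $Q_i^\circ=(N\cap Q_i)AJ$, and $(N\cap Q_i)A$ normalizes $U_i\cap\ker\varphi_i$. So the orbit $Q_i^\circ x$ meets $U_i$ only inside $\ker\varphi_i$. This orbit contains the Bruhat cell $N^-x$, which is not the base point. The closure of such a cell contains the cell of the simple reflection in $\alpha_i$ \cite[\S3]{BT}. Hence it contains $\exp\fh_{\alpha_i}$, which is a contradiction.

It follows that if $\Lambda(\sigma^i)\ne\{e\}$, then $q\Lambda(\sigma^i)\cap U_i\not\subset\ker\varphi_i$ for almost every $q\in J$. The law of $\Lambda(\sigma^i)$ is $J$-invariant by Proposition \ref{prop:limits}(b). Step 2 now follows from Fubini's theorem.

\smallskip\noindent{\bf Step 3.}
We have shown that almost surely some $\sigma^i$ is $\delta_e$. Hence $\min_ic_i(z,t_i)\to0$ in probability. The coordinates $t_i$ are independent, so
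\[
\E\ \prod_{i=1}^r\frac1T\int_0^T\min(1,c_i(z,t))\,dt=\E\prod_{i=1}^r\min(1,c_i(z,t_i))\longrightarrow0.
\]
The $c_i$ are uniformly integrable. So \eqref{eq:growth} shows that, for any $\eps_3>0$, with probability tending to $1$ there is an $i$ with $W_i(z,T)\le e^{\eps_3T}f(z)$. Far along the sequence, we can therefore fix $i$ such that
\[
E'=\{z\in EB_s:W_i(z,T)\le e^{\eps_3T}f(z)\}
\]
has $f$-mass at least $1/2r$. Then $m(E')\ge m(EB_1)/2r$.

Let $g=\exp(T\omega_i)$ and $E''\subset E'$. Let $O_0\subset U_i\cap B_1$ be a symmetric neighborhood of $e$ whose square lies in the set $O$ of \S\ref{sub:growth}. The function
\[
y\mapsto\vol\{u\in gO_0g^{-1}:yu\in E''\}
\]
is $O(e^{\eps_3T})$, because $f\asymp1/m(EB_1)$ on $E'$. Its integral is $e^{\ell(g)}\vol(O_0)\,m(E'')$, and it vanishes outside $E''gB_1g^{-1}$. For $\eps_3$ small and $T$ large, this gives the conclusion of the theorem, contrary to our assumption.
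\end{proof}

\section{Segments with common endpoints}\label{sec:segments}

We return to $G$ and $Y=\Gamma\backslash G$, and assume that $V$ is large. Fix a fundamental coweight $\omega$, and put
\[
a=\exp(T_1\omega),\qquad\text{where }\ \ell(a)=\log V.
\]
We think of $x\in Y$ as a segment from $x$ to $xa$. Define a measure on $G\times G$ by
\[
\nu_x=\sum_{\gamma\in\Gamma_x}\int_G\delta_{(h,\,a^{-1}\gamma ha)}\,dh.
\]
It is carried by the pairs $(h,h')$ with $xha=xah'$. For such a pair, $\nu_{xh}=(h,h')^{-1}\nu_x$. Since $G$ is unimodular and preserves $m$, these measures form a Palm system over $(Y,m)$, with $x\cdot(h,h')=xh$. Moreover, $\nu_x$ is invariant under right translation by $(j,a^{-1}ja)$, for every $j\in G$. The number of segments with nearly the same endpoints as $x$ is measured by
\[
n_s(x)=V\cdot\nu_x(B_s\times B_s).
\]
Note that
\begin{equation}\label{eq:nearby}
n_{s+s'}(xh)\ge n_s(x)\quad\text{if }h\in B_{s'}\text{ commutes with }a.
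\end{equation}

\subsection{Typical segments}

\begin{prop}\label{prop:typical}
For every $\eps>0$ we have $m\{n_1>V^\eps\}\to0$ as $V\to\infty$.
\end{prop}

\begin{proof}
Take a sequence of lattices with $V\to\infty$. We use Section \ref{sec:horo} for the simple factor $H$ of $G$ to which $\omega=\omega_i$ belongs, with $I=\{i\}$. Let $H$ act on the first coordinate of $Z=Y\times Y$, and put
\[
f(y,y')=V\sum_{b\in G,\ yb=y'}\psi(b).
\]
This is the density of $z=(y,yb)$, where $y$ has law $m$ and $b$ is independent with density $\psi$. It satisfies \eqref{eq:harnack} for the action of $G$ on either coordinate.

Put $T=(1-\eps_1)T_1$, with $\eps_1>0$. For fixed $y'$, the function $F_t(\cdot,y')$ is supported on $y'B_sg_t\Omega^{-1}$, up to a summand whose integral is small when $s$ is large. This set has measure $O(e^{\ell(g_t)}/V)=O(V^{-\eps_1})$. Since $H$ is ergodic on $Y$, the sequence is thin. Let $\sigma$ be a limit measure on $U=U_i$.

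\smallskip
We claim that the law of $\sigma$ is invariant under conjugation by $L_i$. Let $L^1\subset L_i$ be the subgroup that preserves the Haar measure of $U$, so that $L_i=L^1\exp(\R\omega)$. The unimodular group $S=U\rtimes(L^1\times G)$ acts on $Z$ by
\[
(y,y')\cdot(ul,h)=(yg_tug_t^{-1}l,\ y'h).
\]
So $f$ defines a Palm system on $S$. Its slices
\[
\sigma^v_{z,t}=f(z\cdot uv)\,du,\qquad v\in L^1\times G,
\]
are equicontinuous in $v$, by \eqref{eq:harnack}. Pass to a joint limit with $b$. We obtain a continuous family $\sigma^v$ with $\sigma^e=\sigma$. By Lemmas \ref{lem:limit} and \ref{lem:product}, all $\sigma^v$ are proportional.

Now let $l\in L^1$ and $v=(l,b^{-1}lb)$. The point $z\cdot v=(yl,ylb)$ has the same law as $z$, and $\sigma_{z\cdot v,t}$ is the conjugate of $\sigma^v_{z,t}$ by $l$. This proves the claim.

\smallskip
Let $\tilde\sigma$ be the product of $\sigma$ with Haar measure, on $N=U\rtimes(N\cap L_i)$. For fixed $v\in N\cap L_i$, the flip of $(\tilde\sigma,uv)$ consists of the flip of $(\sigma,u)$, followed by conjugation by $v$, with $v$ replaced by $v^{-1}$. So $\tilde\sigma$ is balanced, by the claim. Its law is $A$-invariant. The variety $\Lambda(\tilde\sigma)$ is the preimage of $\Lambda(\sigma)$ in $H/P$. Its law is $N^-$-invariant, by the claim and Proposition \ref{prop:limits}(b). Property (c) of that proposition passes from $\sigma$ to $\tilde\sigma$.

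By Proposition \ref{prop:rigidity}, $\supp\tilde\sigma\subset Q_j$ for some $j$. The support contains $N\cap L_i$, so $j=i$. Hence $\sigma=\delta_e$ almost surely.

It follows that $\E\int_0^Tc_i(z,t)\,dt=o(T)$, while the interval $[T,T_1]$ contributes $O(\eps_1T_1)$. As $\eps_1$ is arbitrary, \eqref{eq:growth} gives $W_i(z,T_1)\le V^{\eps/2}f(z)$ with probability tending to $1$. By Lemma \ref{lem:short}, $f\ll V(\log V)^C$. Finally, integrating $\nu_y$ over its second coordinate and using \eqref{eq:harnack}, we get
\[
n_1(y)\ll\int_{B_1}f(yah'a^{-1},y)\,dh'\ll e^{C|b|}\,V^{-1}W_i(z,T_1).\qedhere
\]
\end{proof}

\subsection{Moving a segment}
The constants in the next lemma depend only on $G$ and $s$.

\begin{lemma}\label{lem:pigeon}
Let $s\ge1$ and $D>0$.
\begin{enumerate}
\item[(a)] There is $C$ such that $m\{n_s\ge CD\}\le C\,m\{n_1\ge D\}$.
\item[(b)] For all $b\in A$ and $\eps_1>0$,
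\[
m\{x:n_s(x)\ge D,\ n_2(xb)\le\eps_1e^{-\ell(b)}D\}\ll\eps_1\,m\{n_{2s}\ge D\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Cover $B_s\times B_s$ by $k$ sets that are $(B_1\times B_1)$-small. If one of them contains a pair $(h,h')\in\supp\nu_x$ with $n_1(xh)<D$, then its $\nu_x$-mass is less than $D/V$. So if $n_s(x)\ge2kD$, then at least half of the mass of $B_s\times B_s$ comes from pairs with $n_1(xh)\ge D$. Apply Lemma \ref{lem:cover}.

(b) Put $B'=B_1\cap bB_1b^{-1}$ and $J_s=B_s\cap aB_sa^{-1}$. In exponential coordinates, $J_1$ and $J_2$ are comparable to a box with side $\min(1,e^{\beta(\log a)})$ in $\fg_\beta$. Hence
\[
\vol(J_2\cap bJ_2b^{-1})\ll e^{-\ell(b)}\vol(J_1).
\]
For $j\in bJ_1b^{-1}$, the set $(B'\times B')(j,a^{-1}ja)$ has the same $\nu_x$-mass as $B'\times B'$, and lies in $bB_2b^{-1}\times bB_2b^{-1}$. If the sets for $j$ and $j'$ meet, then $j'j^{-1}\in J_2\cap bJ_2b^{-1}$. Integrating over $j$, we obtain
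\begin{equation}\label{eq:fill}
\nu_{xb}(B_2\times B_2)=\nu_x(bB_2b^{-1}\times bB_2b^{-1})\gg e^{\ell(b)}\,\nu_x(B'\times B').
\end{equation}

Let $E$ be the set on the left side of (b). By \eqref{eq:fill}, every $x\in E$ satisfies
\[
\nu_x(B'\times B')\ll\eps_1e^{-2\ell(b)}D/V.
\]
The flip gives
\[
\frac DV\,m(E)\le\int_E\nu_x(B_s\times B_s)\,dm=\int_Y\nu_x\{(h,h')\in B_s\times B_s:xh\in E\}\,dm(x).
\]
The last integrand vanishes unless $n_{2s}(x)\ge D$. By packing, $B_s\times B_s$ is covered by $O(e^{2\ell(b)})$ sets that are $(B'\times B')$-small. As in (a), the integrand is therefore $O(\eps_1D/V)$.
\end{proof}

\subsection{Exceptional segments}

\begin{prop}\label{prop:moment}
Let $0<\kappa<\kappa(\omega)$ and $\eps>0$. Then $\int_Yn_2^\kappa\,dm\ll_{\kappa,\eps}V^\eps$.
\end{prop}

\begin{proof}
Fix $\kappa<\kappa'<\kappa(\omega)$, and put $\Phi(D)=m\{n_1\ge D\}$. By Lemma \ref{lem:pigeon}(a), it suffices to prove that $\sup_DD^{\kappa'}\Phi(D)\ll V^\eps$. For each lattice this supremum is finite and positive. Choose $D$ at which half of it is attained. By Lemma \ref{lem:pigeon}(a) again,
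\begin{equation}\label{eq:extremal}
m\{n_s\ge D/R\}\ll_sR^{\kappa'}\,\Phi(D)\qquad(R\ge1).
\end{equation}
We will show that $\Phi(D)$ is bounded below, independently of $\Gamma$. Proposition \ref{prop:typical} then gives $D\le V^\eps$ for large $V$, which finishes the proof.

Let $H$ attain the maximum in \eqref{eq:kappa}. It commutes with $a$ and is ergodic on $Y$. Give it the induced Riemannian metric, with balls $B^H_s\subset B_s$. Let $E=\{n_1\ge D\}$. By \eqref{eq:nearby} and \eqref{eq:extremal}, $m(EB_1^H)\ll\Phi(D)$.

Fix $\eps_2>0$ with $(1-\eps_2)\kappa(\omega)>\kappa'$, and let $T_0$ be large. If $\Phi(D)$ is small enough, then Theorem \ref{thm:expansion} applies with $\eps_2$ and $T_0$. It gives $g=\exp(T\eta_i)$ with $T\ge T_0$, and a set $E'\subset\{n_{s+1}\ge D\}$ with $m(E')\gg\Phi(D)$. By \eqref{eq:kappa}, there is $b\in A$ such that $g^{-1}b$ commutes with $H$ and $\ell_H(g)\ge\kappa(\omega)\ell(b)$.

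By Lemma \ref{lem:pigeon}(b) and \eqref{eq:extremal}, there is $\eps_1>0$, independent of $b$ and $\Gamma$, such that
\[
E''=\{x\in E':n_2(xb)\ge\eps_1e^{-\ell(b)}D\}
\]
has at least half the measure of $E'$. The set $E''bB_1^H$ is a translate of $E''gB_1^H$. On it we have $n_3\ge\eps_1e^{-\ell(b)}D$, by \eqref{eq:nearby}. So Theorem \ref{thm:expansion} and \eqref{eq:extremal} give
\[
e^{(1-\eps_2)\kappa(\omega)\ell(b)}\,\Phi(D)\ll m(E''bB_1^H)\ll e^{\kappa'\ell(b)}\,\Phi(D).
\]
The constants do not depend on $T_0$, and $\ell(b)\ge\ell_H(g)\gg T_0$. For large $T_0$ this is a contradiction.
\end{proof}

\section{Proof of Theorems \ref{thm:product} and \ref{thm:general}}\label{sec:proofs}

\subsection{}
Let $\pi$ be an irreducible unitary representation of $G$. Let $\calE(\pi)$ be the set of $\mu\in\fa_\C^*$ for which there is a non-zero continuous functional $\lambda$ on the smooth vectors with
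\begin{equation}\label{eq:functional}
\lambda\circ\pi(n^-b)=e^{-\mu(\log b)}\lambda\qquad(n^-\in N^-,\ b\in A).
\end{equation}
We need the following facts, which are due to Harish-Chandra, Casselman and Wallach \cite[\S3.8, 4.3.5, 11.6.7]{Wa}. The set $\calE(\pi)$ is finite and non-empty. For each $\mu$, the functionals \eqref{eq:functional} form a finite dimensional representation of $M$. An irreducible constituent $\tau$ of it gives an embedding of $\pi$ in a principal series; in particular, $\mu$ and $\tau$ are bounded in terms of the infinitesimal character of $\pi$. Finally, for $K$-finite $v,w$ and $t_i\ge0$,
\begin{equation}\label{eq:upper}
\big|\big\langle\pi(\exp\textstyle\sum t_i\omega_i)v,w\big\rangle\big|\ll_{v,w}(1+\sum t_i)^{d}\exp\big(-\sum_it_i\min_{\mu\in\calE(\pi)}\re\mu(\omega_i)\big)
\end{equation}
for some $d$. We need a matching lower bound that is uniform in $\pi$.

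\begin{lemma}\label{lem:lower}
Let $\calA$ be bounded, $\pi\in\calA$ and $\mu\in\calE(\pi)$. There are smooth vectors $v,w$ with
\[
|\langle\pi(b)v,w\rangle|\ge e^{-\re\mu(\log b)}\qquad(b\in A^+),
\]
such that $\|\pi(\partial)v\|$ and $\|\pi(\partial)w\|$ are $O_{\calA,\partial}(1)$ for every $\partial$ in the enveloping algebra.
\end{lemma}

\begin{proof}
Take $\lambda$ as in \eqref{eq:functional}, of a single $M$-type $\tau$. For $\phi\in C_c^\infty(N)$, put $\lambda_\phi=\lambda\circ\pi(\phi)$. We can write $\lambda_\phi=\lambda\circ\pi(\Psi)$, where $\Psi\in C_c^\infty(N^-MAN)$ is the product of $\phi$ and a function that depends only on $\tau$ and $\mu$. So $\lambda_\phi$ is a bounded functional, given by a smooth vector. Let $\phi^b$ be the image of the measure $\phi\,dn$ under $n\mapsto b^{-1}nb$. Then
\begin{equation}\label{eq:scaling}
\lambda_\phi\circ\pi(b)=e^{-\mu(\log b)}\lambda_{\phi^b},\qquad\lambda_\phi\circ\pi(\phi')=\lambda_{\phi*\phi'}.
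\end{equation}

We first show that one test function controls all others, in the spirit of \cite{CZ}. Let $\eta=\sum\omega_i$. Fix an integer $k\ge2$ that exceeds $\re\mu(\eta)+1$ for all $\mu$ arising from $\calA$. Fix $\phi_*\in C_c^\infty(N)$ with integral $1$, whose moments of orders $1,\dots,k-1$ vanish in exponential coordinates. Fix $t$ with $e^t>2C_*$, where $C_*=1+\|\phi_*\|_1$, and put $\delta_j=\phi_*^{\exp(jt\eta)}$.

For $\phi$ supported in a fixed compact set, define $\phi_0=\phi$ and $\phi_{j+1}=\phi_j-\delta_j*\phi_j$. The supports stay in a fixed compact set. Measure derivatives by left-invariant vector fields, which commute with left convolution. Then $\|\phi_j\|_{C^l}\le C_*^j\|\phi\|_{C^l}$ for every $l$, and Taylor's formula gives
\[
\|\phi_{j+1}\|_{C^l}\ll C_*^j\,e^{-jtk}\,\|\phi\|_{C^{k+l}}.
\]
So $\phi=\sum_j\delta_j*\phi_j$ in $C_c^\infty(N)$. By \eqref{eq:scaling},
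\begin{equation}\label{eq:onetest}
\|\lambda_\phi\|\le\sum_je^{jt\re\mu(\eta)}\|\lambda_{\phi_*}\|\,\|\phi_j\|_1\ll\|\lambda_{\phi_*}\|\,\|\phi\|_{C^k}.
\end{equation}

In particular $\lambda_{\phi_*}\ne0$. Rescale $\lambda$ so that $\lambda_{\phi_*}=\langle\cdot,w_0\rangle$ with $\|w_0\|=1$. A derivative of $w_0$ represents a functional $\lambda\circ\pi(\Psi')$, where $\Psi'$ is bounded in $C^k$ and supported in a fixed compact subset of $N^-MAN$. By \eqref{eq:functional}, this functional has the form $\int_M\lambda_{\phi_h}\circ\pi(h)\,dh$, with $\phi_h$ bounded in $C^k$. So \eqref{eq:onetest} bounds each derivative of $w_0$, uniformly over $\calA$.

Fix $b_1$ deep in $A^+$. For all $b\in A^+$, the function $\phi'=\phi_*^{b_1b}*\phi_*$ is then close to $\phi_*$ in $C^k$. Hence $|\lambda_{\phi'}(w_0)|\ge\frac12$, by \eqref{eq:onetest}. By \eqref{eq:scaling},
\[
|\langle\pi(b_1b)\pi(\phi_*)w_0,w_0\rangle|\ge\tfrac12\,e^{-\re\mu(\log b_1b)}.
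\]
Take $w=\pi(b_1)^{-1}w_0$, and let $v$ be a bounded multiple of $\pi(\phi_*)w_0$.
\end{proof}

By \eqref{eq:upper}, there is $\mu\in\calE(\pi)$ with $\re\mu(\omega)\le\theta_\omega(\pi)\ell(\omega)$. Conversely, an exponent $\mu$ forces $\theta_\omega(\pi)\ell(\omega)\le\re\mu(\omega)$, but we will not use this. Both theorems follow from the next statement.

\begin{prop}\label{prop:count}
Let $0\le\theta\le\frac12$. Let $\mathcal M$ be the sum of $\mult(\pi,\Gamma)$ over those $\pi\in\calA$ that have some $\mu\in\calE(\pi)$ with $\re\mu(\omega)\le\theta\ell(\omega)$. Then
\[
\mathcal M\ll_{\calA,\eps}V^{1-\kappa(\omega)+(1+\kappa(\omega))\theta+\eps}.
\]
\end{prop}

\begin{proof}
Here we give $Y$ the Haar measure of total mass $V$. Let $R$ be the regular representation on $L^2(Y)$. Choose $\mathcal M$ pairwise orthogonal irreducible subspaces of the given kind, and in each choose vectors $v_j,w_j$ as in Lemma \ref{lem:lower}.

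Fix $\partial$ in the enveloping algebra. Apply the Sobolev inequality on $B_1$ to a linear combination $\sum c_j\partial v_j$. By Lemma \ref{lem:short} and orthogonality, its value at any point is $O(V^\eps)(\sum|c_j|^2)^{1/2}$. Hence
\begin{equation}\label{eq:sup}
\sum_j|\partial v_j(y)|^2\ll V^{\eps}\qquad(y\in Y),
\end{equation}
for every $\eps>0$, and the same holds for the $w_j$. Since $\|v_j\|\gg1$, integration gives $\mathcal M\ll V^{1+\eps}$. So we may assume that $V$ is large and $\kappa(\omega)>0$.

Let $a$ be as in Section \ref{sec:segments}. Then $|\langle R(a)v_j,w_j\rangle|\ge V^{-\theta}$. A parametrix for an elliptic operator $\partial_0$ of high order gives bounded functions $\phi_1,\phi_2$, supported in $B_1$, such that $v=R(\phi_1)\partial_0v+R(\phi_2)v$ for all smooth $v$. Apply this to both $v_j$ and $w_j$. Let $k(x,y)$ be the kernel of $R(1_{B_1})R(a)R(1_{B_1})$. We find that
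\begin{equation}\label{eq:pairing}
\mathcal M\,V^{-\theta}\ll\iint k(x,y)\,|\Xi(x,y)|\,dx\,dy,\qquad
\Xi(x,y)=\sum_jc_j\,\partial v_j(y)\,\overline{\partial'w_j(x)},
\end{equation}
for some $\partial,\partial'\in\{1,\partial_0\}$ and some $c_j$ of modulus $1$.

Let $0<\kappa<\kappa(\omega)$. The measure $k(x,y)\,dx\,dy$ is the image of Haar measure on $Y\times B_1\times B_1$ under $(z,h,h')\mapsto(zh,zah')$. Moreover,
\[
k(zh,zah')=\nu_z(hB_1\times h'B_1)\le n_2(z)/V.
\]
So Proposition \ref{prop:moment} gives
\[
\iint k^{1+\kappa}\ll V^{1-\kappa}\int_Yn_2^\kappa\,dm\ll V^{1-\kappa+\eps}.
\]
On the other hand, $\|\Xi\|_2^2\ll\mathcal M$ by orthogonality, and $\|\Xi\|_\infty\ll V^\eps$ by \eqref{eq:sup}. The exponent conjugate to $1+\kappa$ is larger than $2$. So H\"older's inequality in \eqref{eq:pairing} yields
\[
\mathcal M\,V^{-\theta}\ll V^{\frac{1-\kappa}{1+\kappa}+2\eps}\,\mathcal M^{\frac\kappa{1+\kappa}}.
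\]
Thus $\mathcal M\ll V^{1-\kappa+(1+\kappa)\theta+4\eps}$. Take $\kappa$ close to $\kappa(\omega)$.
\end{proof}

\subsection{}
Theorem \ref{thm:general} follows at once, because $1-\kappa+(1+\kappa)\theta=2\theta+(1-\kappa)(1-\theta)$.

\begin{proof}[Proof of Theorem \ref{thm:product}]
Each $\omega_i$ commutes with some simple factor of $G$, so $\kappa(\omega_i)=1$. Let $p(\pi)\ge p>2$. The Haar density in Cartan coordinates is $O(e^{\ell})$. So if $\re\mu(\omega_i)>\ell(\omega_i)/p$ for all $i$ and all $\mu\in\calE(\pi)$, then \eqref{eq:upper} would give $p(\pi)<p$. Hence $\pi$ is counted in Proposition \ref{prop:count} for some $\omega_i$, with $\theta=1/p$. Sum over $i$.
\end{proof}

\section{Classical groups and Betti numbers}\label{sec:betti}

\subsection{}
We verify \eqref{eq:table}. For $\SL_n$, take $H=\SL_{n-1}$. All root multiplicities are equal, so we may ignore them. Modulo scalar matrices, $\eta_j+\eta$ has one arbitrary diagonal entry, $j$ entries equal to $1$, and $j'=n-1-j$ entries equal to $0$. So $\ell_H(\eta_j)=jj'$, and the least value of $\ell(\eta_j+\eta)$ is $jj'+\min(j,j')$. Since $\max(j,j')\ge(n-1)/2$, the ratio is at least $(n-1)/(n+1)$.

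In the other cases, take for $H$ the group $\Sp_{2n-2}(\R)$, $\SU(p-1,q-1)$ or $\SO(p-1,q-1)^\circ$, and take $\eta=0$. Up to a scalar, $\eta_j$ is a sum of $j$ standard basis vectors of $\fa$, where $j$ is less than the real rank of $G$. The ratio $\ell_H(\eta_j)/\ell(\eta_j)$ is, respectively,
\[
\frac{2n-1-j}{2n+1-j},\qquad\frac{p+q-2-j}{p+q-j},\qquad\frac{p+q-3-j}{p+q-1-j}.
\]
Each is smallest for the largest $j$, and this gives \eqref{eq:table}.

\subsection{}
\begin{proof}[Proof of Corollary \ref{corl:betti}]
By Matsushima's formula \cite[Ch.~VII]{BW},
\[
b_i(\Gamma\backslash X)=\sum_\pi\mult(\pi,\Gamma)\,\dim H^i(\fg,K;\pi).
\]
Only the finitely many $\pi$ with the infinitesimal character of the trivial representation contribute. If $|2i-\dim X|>\delta(G)$, then no tempered representation contributes \cite[III.5.1]{BW}. So part (1) follows from Theorem \ref{thm:product}. It holds for any $\alpha<1-2/p_i$, where $p_i>2$ is the least value of $p(\pi)$ among the representations that contribute.

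Now let $G=\SL_n(\C)$, and let $\pi$ contribute. By the Langlands classification, $\pi$ embeds in the representation unitarily induced from a character $\prod_jz_j^{x_j}\bar z_j^{\,y_j}$ of $P$. Here the numbers $x_j+y_j$ are non-increasing in $j$, and not all zero. Both $(x_j)$ and $(y_j)$ are permutations of $(\frac{n-1}2,\dots,\frac{1-n}2)$. So the $x_j+y_j$ are integers with sum zero, and $x_1+y_1\ge1$. Evaluation at the identity is a functional as in \eqref{eq:functional}, with
\[
\frac{\re\mu(\omega_1)}{\ell(\omega_1)}=\frac{n-1-(x_1+y_1)}{2(n-1)}\le\frac{n-2}{2(n-1)}.
\]
Apply Proposition \ref{prop:count}, with $\kappa(\omega_1)\ge\frac{n-1}{n+1}$. The exponent is at most
\[
\frac2{n+1}+\frac{2n}{n+1}\cdot\frac{n-2}{2(n-1)}+\eps=1-\frac1{n^2-1}+\eps.\qedhere
\]
\end{proof}

\end{document}
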